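\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,titlesec}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\titleformat{\section}[block]{\Large\bfseries\centering}{\Roman{section}.}{0.5em}{}
\titleformat{\subsection}[block]{\large\bfseries\centering}{\Roman{section}.\arabic{subsection}.}{0.5em}{}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{itheorem}{Theorem}[section]
\newtheorem{question}[itheorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}
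\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\title{\large\bfseries SECTIONS OF SMOOTH PROJECTIVE FAMILIES\\ AFTER A FINITE ÉTALE COVER}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every smooth projective surjective morphism to an affine scheme of characteristic $p$ has a section over a finite étale cover of the base. This answers a question of Gabber, Liu and Lorenzini in positive characteristic. More generally, over such a base, a smooth quasi-projective scheme that has a section over a finite syntomic cover has one over a finite étale cover. Both results also hold over $p$-adic affinoids.

It follows that torsors under split reductive groups, including $E_8$, become Zariski-locally trivial on a finite étale cover. We also determine which vector bundles are trivialized by such a cover, and we show that a smooth affine variety in characteristic $p$ shares a finite étale cover with affine space if and only if its Chern classes are torsion. Over an abelian variety of characteristic $p$, the question of Colliot-Thélène and Iyer has a negative answer in general, and a positive one if ramification is allowed along a given ample divisor.

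\bigskip
\noindent\textsc{2020 Mathematics Subject Classification:} 14E20, 14G17, 14L15, 14F35, 14G22

\smallskip
\noindent\textsc{Keywords:} finite étale covers, quasi-sections, torsors, homogeneous spaces, abelian varieties.
\end{abstract}

\section*{\normalfont\textsc{Introduction}}

When does a smooth projective family acquire a section after an unramified base change? Colliot-Thélène and Iyer met this problem in their work on potential density, and posed it for families of flag varieties.

\begin{question}[{\cite[Question 3.4]{CTI}}]\label{qCTI}
Suppose that $A$ is an abelian variety over an algebraically closed field, and that $Y\to A$ is smooth and projective, with fibres homogeneous under connected linear groups. Is there a connected finite étale cover of $A$ over which $Y$ has a rational section?
\end{question}

In characteristic $0$, Bruneaux \cite{Bru} showed that the answer is yes if no factor of type $E_8$ occurs, or if $A$ is a surface. Her proof uses the classification of simple groups and their cohomological invariants. Over an affine base, Gabber, Liu and Lorenzini asked for a regular section, with no condition on the fibres.

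\begin{question}[{\cite[Remark 6.7]{GLL}}]\label{qGLL}
Let $S$ be an affine scheme and let $Y\to S$ be smooth, projective and surjective. Is there a finite étale cover $S'\to S$ with an $S$-morphism $S'\to Y$?
\end{question}

Tamagawa \cite[Theorem 0.1]{Tam} had obtained such covers when $S$ is a smooth affine curve over a finite field, even for non-proper $Y$ with geometrically irreducible generic fibre. We know of no earlier positive answer for varieties $S$ of dimension at least $2$. Our main result settles the question for all affine bases of positive characteristic.

\begin{itheorem}[Theorem \ref{main}]\label{A}
Let $S$ be an affine scheme over $\F_p$. Every smooth projective surjective morphism $Y\to S$ has a section over a finite étale cover of $S$.
\end{itheorem}

The statement is false over $\mathbb C$, and it is false for projective bases in any characteristic (Remark \ref{sharp}). We deduce it from a criterion that does not require properness. Recall that a finite cover is \emph{syntomic} if it is flat and its fibres are local complete intersections. For example, one may adjoin a root of any monic polynomial.

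\begin{itheorem}[Theorem \ref{criterion}]\label{B}
Let $S$ be an affine scheme over $\F_p$ and let $Y\to S$ be smooth and quasi-projective. If $Y$ has a section over a finite syntomic cover of $S$, then it has a section over a finite étale cover of $S$.
\end{itheorem}

Both theorems also hold over rings that are henselian along $p$, and over $p$-adic affinoid algebras (Theorem \ref{padic}). Theorem \ref{B} implies in a few lines Achinger's theorem \cite{Ach} that connected affine $\F_p$-schemes are $K(\pi,1)$ spaces (Remark \ref{kpi1}), and it may be regarded as a non-abelian form of that result.

\medskip
Applied to schemes of Borel subgroups, Theorem \ref{A} shows that a torsor under a split reductive group of any type becomes Zariski-locally trivial on a finite étale cover, and that a vector bundle becomes a sum of line bundles (Corollary \ref{torsors}). For the original question we obtain the following.

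\begin{itheorem}[Theorem \ref{abelian}]
Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field of characteristic $p$. Given an effective ample divisor $\Theta$, every smooth projective family over $A$ acquires a rational section over a finite cover that is étale outside $\Theta$. If the $p$-rank of $A$ is at most $g-2$, then Question \ref{qCTI} has a negative answer for $A$.
\end{itheorem}

Our method relies on wild ramification. It does not settle the $E_8$ case of Question \ref{qCTI} in characteristic $0$.

\medskip
Theorem \ref{B} also leads to two classification results.

\begin{itheorem}[Theorems \ref{bundles} and \ref{uniform}]\leavevmode
\begin{enumerate}
\item[\textup{(i)}] A vector bundle $V$ of rank $r$ on an affine $\F_p$-scheme is trivialized by a finite étale cover if and only if $[V]-r$ is torsion in $K_0$.
\item[\textup{(ii)}] A smooth connected affine variety of dimension $n$ over a field of characteristic $p$ has a finite étale cover in common with $\A^n$ if and only if its Chern classes of positive degree are torsion in the Chow ring.
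\end{enumerate}
\end{itheorem}

Part (ii) applies to every affine open subset of an abelian variety. It was known for curves over $\overline{\F}_p$ \cite{Tam}, and for varieties that admit an étale map to $\A^n$ \cite{Ach}; see also \cite{Ked}.

\medskip
The proof of Theorem \ref{B} has two steps. In Section I we replace the given cover by a non-reduced one whose cotangent complex has class zero in $K_0$. The new cover is then cut out by $n$ equations in an affine scheme that is étale over $\A^n_S$ and maps to $Y$. This is essentially a framed correspondence in the sense of Voevodsky, and the link between framings and cotangent complexes comes from \cite{EHKSY}. In Section II we replace these equations, one at a time, by equations of the form $\psi^q+x_i$, where $x_i$ is a coordinate and $q$ is a power of $p$. Adding $p$-th powers to make an étale map finite is a device of Katz \cite{Kat}, developed in \cite{Tam,Ked,Ach}. Lemma \ref{finitefn} allows us to use it relative to $S$, without assuming that Picard groups are torsion. Section III contains the applications.

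\subsection*{\normalfont\textsc{Notation}}

A \emph{finite syntomic cover} (resp.\ \emph{finite étale cover}) is a finite surjective syntomic (resp.\ étale) morphism. Both classes are stable under composition and base change. An $S$-scheme $Y$ \emph{has a section over} $S'$ if there is an $S$-morphism $S'\to Y$. As in \cite{Tam}, this morphism need not be an immersion. Projective and quasi-projective morphisms are assumed to be of finite presentation.

We write $V(f_1,\dots,f_n)$ for the zero scheme of the functions $f_i$, and $U_h$ for the open subset of $U$ where $h$ is invertible.

Let $S$ be affine and let $Z\to S$ be finite syntomic. If $Z$ is embedded in a smooth $S$-scheme $P$ with ideal $I$, then $I/I^2$ is locally free, and the \emph{cotangent class}
\[
\tau(Z/S)=[\Omega_{P/S}|_Z]-[I/I^2]\in K_0(Z)
\]
does not depend on the embedding. For $Z'\to Z$ finite syntomic, $\tau(Z'/S)=\tau(Z'/Z)+\tau(Z/S)|_{Z'}$ \cite[VIII, \S2]{SGA6}.

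For a ring $R$, form the tensor product of the algebras $R[X]/(P)$ over all non-constant monic polynomials $P$, and iterate this construction countably many times. We denote the result by $\overline R$. It is a filtered union of finite syntomic covers of $R$, and every monic polynomial over $\overline R$ is a product of linear factors.

\section{Finite covers with trivial cotangent class}

The results of this section hold in any characteristic.

\subsection{Complete intersections}

The next lemma is a special case of the results of \cite[\S\S5--6]{GLL}. We include a proof because we need to know the conormal bundle.

\begin{lemma}\label{bertini}
Let $S$ be an affine scheme of finite type over a field $k$. Let $P\subset\PP^N_S$ be a closed subscheme, smooth and surjective over $S$, of relative dimension $d$. Put $m=\dim S+1$. There are a finite separable extension $k'/k$ and $d$ forms of degree $m$ over $k'$ whose zero scheme in $P_{k'}$ is a finite syntomic cover of $S$. Its conormal bundle in $P_{k'}$ is $\cO(-m)^{\oplus d}$.
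\end{lemma}

\begin{proof}
Let $P'\subset\PP^N_S$ be closed, with non-empty fibres of pure dimension $e\geqslant1$. Let $H$ be the affine space of forms of degree $m$ over $k$. The set $\Sigma\subset S\times H$ of pairs $(s,f)$ with $\dim(P'_s\cap V(f))\geqslant e$ is closed. Each component of a geometric fibre of $P'$ contains $m+1$ distinct points, and these impose independent conditions on $H$. Hence
\[
\dim\Sigma\leqslant\dim S+\dim H-(m+1)<\dim H.
\]
After a finite separable extension of $k$, we can thus find $f\in H(k)$ outside the image of $\Sigma$. The fibres of $P'\cap V(f)$ are non-empty of pure dimension $e-1$.

Starting from $P$ and repeating this $d$ times, we obtain a scheme that is finite and surjective over $S$. It is defined by $d$ equations in a smooth $S$-scheme of relative dimension $d$. So the equations form a regular sequence and the scheme is syntomic \cite[11.3.8]{EGA}.
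\end{proof}

\begin{corollary}\label{syntomic}
Let $R$ be an algebra over a field. Every smooth projective surjective $R$-scheme has a section over a finite syntomic cover of $\Spec R$.
\end{corollary}

\begin{proof}
By a limit argument we may assume that $R$ is of finite type over the field, and then that $\Spec R$ is connected. Apply Lemma \ref{bertini} to a connected component of the given scheme.
\end{proof}

\subsection{Killing the cotangent class}

The $m$-fold thickening of the zero section of a line bundle has cotangent class of the form $[L]-[L^m]$. We show that such thickenings suffice to cancel any cotangent class.

\begin{lemma}\label{monoid}
Let $Z$ be an affine scheme and let $L_1,\dots,L_r$ be line bundles with $L_1\oplus\dots\oplus L_r\cong\cO_Z^r$. Let
\[
\rho\colon\Z[t_1^{\pm1},\dots,t_r^{\pm1}]\longrightarrow K_0(Z)
\]
be the ring homomorphism with $\rho(t_i)=[L_i]$. If $f(1,\dots,1)=0$, then $\rho(f)$ is a finite sum of classes $[L]-[L^m]$, with $L$ a line bundle and $m\geqslant1$.
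\end{lemma}

\begin{proof}
Let $M$ be the additive monoid generated by the classes $\rho(u-u^m)$, where $u$ is a Laurent monomial and $m\geqslant1$.

The map $\rho$ sends the $j$-th elementary symmetric polynomial to $[\Lambda^j\cO^r]=\binom rj$. It therefore sends every symmetric Laurent polynomial to its value at $(1,\dots,1)$. In particular $\sum_{w\in\mathfrak S_r}\rho(w(u-u^m))=0$. So each generator of $M$ has its opposite in $M$, and $M$ is a group.

Write $\rho(u)=[L]$. Since $Z$ is affine, there is a surjection $L^{\oplus e}\to\cO_Z$ for some $e\geqslant1$, and its Koszul complex gives $(1-[L])^e=0$. Therefore
\[
1=\sum_{m=1}^e(-1)^{m-1}\binom em[L^m]\equiv\sum_{m=1}^e(-1)^{m-1}\binom em[L]=[L]\pmod M .
\]
Thus $\rho(u-1)\in M$. Finally, $f$ is an integral combination of elements $u-1$.
\end{proof}

\begin{proposition}\label{framing}
Let $S$ be an affine scheme of finite type over a field and let $Z\to S$ be a finite syntomic cover. There is a finite syntomic cover $Z'\to Z$ such that $\tau(Z'/S)=0$.
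\end{proposition}

\begin{proof}
\emph{First step.} Embed $Z$ in $\A^n_S$, with conormal bundle $N$ of rank $n$. Choose $N'$ with $N\oplus N'\cong\cO_Z^r$. Let $P\to Z$ be the scheme of pairs of complete flags in $N$ and $N'$, and let $d$ be its relative dimension. Denote by $L_1,\dots,L_n$ and $L_{n+1},\dots,L_r$ the graded pieces of the two universal flags. The bundle $\Omega_{P/Z}$ is an iterated extension of line bundles $L_i\otimes L_j^{-1}$. The Plücker embedding of $P$ over $Z$ is given by a line bundle $\mathcal L$ that is a monomial in the $L_i$.

Lemma \ref{bertini}, applied to this embedding, gives a finite syntomic cover $Z_1\to Z$ that maps to $P$ and satisfies
\[
\tau(Z_1/S)=\Bigl(n-\sum_{i\leqslant n}[L_i]\Bigr)+\Bigl([\Omega_{P/Z}]-d\,[\mathcal L^{-m}]\Bigr)\quad\text{in }K_0(Z_1).
\]
The right side is a Laurent polynomial in the $[L_i]$ that vanishes at $(1,\dots,1)$.

\emph{Second step.} The flags split on the affine scheme $Z_1$, so $\bigoplus_i L_i\cong\cO^r$ there. By Lemma \ref{monoid},
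\[
-\tau(Z_1/S)=\sum_j\bigl([M_j]-[M_j^{m_j}]\bigr)
\]
for some line bundles $M_j$ on $Z_1$ and integers $m_j\geqslant1$. Let $Z'\subset\Spec\Sym(\bigoplus_jM_j)$ be defined by the ideal generated by the submodules $M_j^{m_j}$. Locally on $Z_1$ its equations are $y_j^{m_j}=0$, so $Z'\to Z_1$ is a finite syntomic cover. The ambient scheme has relative cotangent bundle $\bigoplus M_j$, and the conormal bundle of $Z'$ is $\bigoplus M_j^{m_j}$. Hence $\tau(Z'/Z_1)=-\tau(Z_1/S)|_{Z'}$, that is, $\tau(Z'/S)=0$.
\end{proof}

\subsection{Equations for a finite cover}

We use Jouanolou's lemma: a quasi-projective scheme $Y$ over a ring carries a torsor $Y'\to Y$ under a vector bundle such that $Y'$ is affine \cite[\S4]{Wei}. Every morphism from an affine scheme to $Y$ lifts to $Y'$.

\begin{proposition}\label{equations}
Let $R$ be an algebra over a field and put $S=\Spec R$. Let $Y\to S$ be smooth and quasi-projective, with a section over a finite syntomic cover. Then there exist an affine $S$-scheme $U$, an $S$-morphism $U\to Y$, and functions $x_1,\dots,x_n,\varphi_1,\dots,\varphi_n$ on $U$ such that:
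\begin{enumerate}
\item[\textup{(i)}] the morphism $(x_1,\dots,x_n)\colon U\to\A^n_S$ is étale;
\item[\textup{(ii)}] the scheme $V(\varphi_1,\dots,\varphi_n)$ is finite and surjective over $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
The conclusion is stable under base change, so by a limit argument we may assume that $R$ is of finite type over the field. Let $Z\to S$ be a finite syntomic cover that maps to $Y$. By Proposition \ref{framing} we may assume that $\tau(Z/S)=0$. By Jouanolou's lemma we may assume that $Y$ is closed in some $\A^a_S$.

Choose a decomposition $\cO_Y^a=T_{Y/S}\oplus E$. The morphism $(y,v)\mapsto y+v$ from the total space of $E$ to $\A^a_S$ is étale along the zero section. It is therefore étale on a principal open neighbourhood $U_0$ of the zero section. The morphism $Z\to Y$ factors as $Z\to U_0\to Y$.

A closed immersion $Z\subset\A^b_S$ now gives a closed immersion $Z\subset U_1=U_0\times\A^b$. Let $I$ be its ideal and put $n=a+b$. The scheme $U_1$ is étale over $\A^n_S$, and $\tau(Z/S)=0$, so $I/I^2$ is stably free of rank $n$. Increasing $b$ by coordinates that vanish on $Z$ adds free summands to $I/I^2$. We may thus assume that $I/I^2$ is free.

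Lift a basis to $\varphi_1,\dots,\varphi_n\in I$. By Nakayama's lemma there is $h\equiv1\bmod I$ with $hI\subset(\varphi_1,\dots,\varphi_n)$. On $U=(U_1)_h$ we have $V(\varphi_1,\dots,\varphi_n)=Z$.
\end{proof}

\section{From finite syntomic covers to finite étale covers}

\subsection{Finite functions}

The proof of the first lemma adapts Zariski's argument on removing finite base loci.

\begin{lemma}\label{finitefn}
Let $S$ be a noetherian affine scheme and let $C$ be an affine $S$-scheme of finite type. Let $f\in\cO(C)$ be a non-zero-divisor such that $Z=V(f)$ is finite over $S$. There are $m\geqslant1$ and $h\in\cO(C)$, with $h|_Z=1$, such that the morphism $f^m/h\colon C_h\to\A^1_S$ is finite.
\end{lemma}

\begin{proof}
Embed $C$ as an open subscheme of a projective $S$-scheme $\overline C$, and let $\mathcal I$ be the ideal sheaf of the reduced complement. Since $Z$ is finite over $S$, it is closed in $\overline C$, and it is an effective Cartier divisor there. Let $s$ be the canonical section of $\cO(Z)$, and trivialize $\cO(Z)$ over $C$ so that $s=f$. As $\mathcal I=\cO$ near $Z$, multiplication by $s$ gives exact sequences
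\[
0\longrightarrow\mathcal I((m-1)Z)\longrightarrow\mathcal I(mZ)\longrightarrow\cO_Z\longrightarrow0 .
\]
Since $Z$ is affine, the maps $H^1(\overline C,\mathcal I((m-1)Z))\to H^1(\overline C,\mathcal I(mZ))$ are surjective. These are noetherian $\cO(S)$-modules, so the maps are bijective for large $m$. For such an $m$ there is a section $t$ of $\mathcal I(mZ)$ with $t|_Z=1$.

The sections $s^m$ and $t$ of $\cO(mZ)$ have no common zero, so they define a proper morphism $\overline C\to\PP^1_S$. Since $t$ vanishes outside $C$, the preimage of $\A^1_S=\{t\neq0\}$ is $C_h$, where $h=t|_C$. Thus $f^m/h\colon C_h\to\A^1_S$ is proper and affine, hence finite.
\end{proof}

The second lemma is well known; compare \cite{Kat,Ked,Ach}.

\begin{lemma}\label{nagata}
Let $B$ be an algebra over a ring $R$ and let $\psi_1,\dots,\psi_n,x_1,\dots,x_n\in B$. Assume that $B$ is finite over $R[\psi_1,\dots,\psi_n]$. Then, for all large $q$, it is finite over $R[w_1,\dots,w_n]$, where $w_i=\psi_i^q+x_i$.
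\end{lemma}

\begin{proof}
Choose relations $x_i^{r_i}+\sum_{j<r_i}a_{ij}(\psi)x_i^j=0$, where the $a_{ij}$ are polynomials over $R$. Let $q$ exceed all their degrees, and substitute $x_i=w_i-\psi_i^q$. This expresses $\psi_i^{qr_i}$ as a polynomial in $\psi_1,\dots,\psi_n$ of total degree less than $qr_i$, with coefficients in $R[w]$. By induction on the degree, the monomials $\prod\psi_i^{e_i}$ with $e_i<qr_i$ span $R[w,\psi]$ over $R[w]$. Since $B$ is finite over $R[w,\psi]$, the lemma follows.
\end{proof}

\subsection{The case of characteristic $p$}

\begin{theorem}\label{criterion}
Let $S$ be an affine scheme over $\F_p$ and let $Y\to S$ be smooth and quasi-projective. If $Y$ has a section over a finite syntomic cover of $S$, then it has a section over a finite étale cover of $S$.
\end{theorem}

\begin{proof}
By a limit argument we may assume that $S$ is of finite type over $\F_p$. Let $U$, $x_j$ and $\varphi_j$ be as in Proposition \ref{equations}. We construct, for $i=0,\dots,n$, an affine open subset $U_i\subset U$ and functions $g_1,\dots,g_n$ on $U_i$ such that
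\begin{equation}\label{ind}
V(g_1,\dots,g_n)\to S\ \text{ is finite and surjective,}\qquad dg_j=dx_j\ \text{ in }\Omega_{U_i/S}\text{ for }j\leqslant i.
\end{equation}
For $i=0$ we take $U_0=U$ and $g_j=\varphi_j$.

Suppose that \eqref{ind} holds for $i-1$. Put $Z=V(g_1,\dots,g_n)$, and let $C\subset U_{i-1}$ be the zero scheme of the $g_j$ with $j\neq i$. At a point of $Z$, the $g_j$ are a system of parameters in the regular local ring of the fibre of $U$. They therefore form a regular sequence, in any order, in the local ring of $U$ \cite[11.3.8]{EGA}. Hence $f=g_i|_C$ is a non-zero-divisor, and Lemma \ref{finitefn} provides $m$ and $h$. Lift $h$ to a function on $U_{i-1}$, still denoted by $h$, and put
\[
U_i=(U_{i-1})_h,\qquad g_i'=\Bigl(\frac{g_i^m}{h}\Bigr)^{q}+x_i ,
\]
where $q$ is a large power of $p$. Then $dg_i'=dx_i$. By Lemma \ref{nagata}, the morphism $g_i'\colon C_h\to\A^1_S$ is finite.

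This morphism is also surjective. Indeed, the fibre of $C_h$ over $s\in S$ contains $Z_s$, so it is not empty. It is defined by $n-1$ equations in a variety of pure dimension $n$, so it has dimension at least $1$. Its image in $\A^1_s$ is thus closed of dimension $1$.

The zero scheme of $g_i'$ in $C_h$ is therefore finite and surjective over $S$. Replacing $g_i$ by $g_i'$ and keeping the other $g_j$, we obtain \eqref{ind} for $i$.

For $i=n$, the forms $dg_1,\dots,dg_n$ are a basis of $\Omega_{U_n/S}$, so $(g_1,\dots,g_n)\colon U_n\to\A^n_S$ is étale. Its zero scheme is a finite étale cover of $S$, and it maps to $Y$.
\end{proof}

\begin{theorem}\label{main}
Let $S$ be an affine scheme over $\F_p$. Every smooth projective surjective morphism $Y\to S$ has a section over a finite étale cover of $S$.
\end{theorem}

\begin{proof}
Combine Corollary \ref{syntomic} and Theorem \ref{criterion}.
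\end{proof}

\begin{remark}\label{sharp}
Let $k$ be algebraically closed and let $Q$ be the universal quotient bundle of rank $2$ on $\PP^2_k$. Let $S$ be the affine variety of idempotent $3\times3$ matrices of rank $1$. It is an affine bundle over $\PP^2$, with Chow ring $\Z[h]/(h^3)$. Since $c(Q)=1+h+h^2$ is not a product of two linear factors, $\PP(Q)$ has no section over $\PP^2$ or over $S$.
\begin{enumerate}
\item[(i)] The plane $\PP^2_k$ is simply connected, and so is $S$ when $k=\mathbb C$. Hence Theorem \ref{main} fails for projective bases, and it fails in characteristic $0$.
\item[(ii)] The section in Theorem \ref{main} cannot be required to be an immersion. Let $k$ have odd characteristic, and suppose that a closed subscheme of $\PP(Q)_S$ is finite étale of degree $d\geqslant1$ over $S$. As $H^1(S,\mu_2)=0$, the case $d\leqslant2$ would give a section. If $d\geqslant3$, then $\PP(Q)$ is trivial on a finite étale cover. This would force $c_1^2-4c_2=-3h^2$ to be torsion.
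\end{enumerate}
\end{remark}

\subsection{The $p$-adic case}

On an affinoid of characteristic $0$, the differential of a $q$-th power is not zero, but it is small. This is enough, as in the rigid-analytic part of \cite{Ach}.

\begin{theorem}\label{padic}
Theorems \ref{criterion} and \ref{main} hold for $S=\Spec R$ in each of the following cases:
\begin{enumerate}
\item[\textup{(i)}] the pair $(R,pR)$ is henselian;
\item[\textup{(ii)}] $R$ is an affinoid algebra over a complete, non-trivially valued non-archimedean field $K$ of residue characteristic $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) In both theorems, $Y$ has a section over a finite étale cover of $R/p$. This cover lifts to a finite étale cover $R'$ of $R$, and $(R',pR')$ is henselian. Lift the section to an affine Jouanolou torsor $Y'\to Y$. Since $Y'$ is smooth and affine, the map $Y'(R')\to Y'(R'/p)$ is surjective \cite{Elk}.

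(ii) We may assume that $K$ has characteristic $0$. By Corollary \ref{syntomic} it suffices to treat Theorem \ref{criterion}. Take $U$, $x_i$, $\varphi_i$ as in Proposition \ref{equations} and put $Z=V(\varphi_1,\dots,\varphi_n)$. Write $\mathbb B^n$ for the closed unit polydisc and $\|\cdot\|$ for the supremum seminorm.

\emph{First step.} After replacing $U$ by a principal open neighbourhood of $Z$, the morphism $\varphi\colon U\to\A^n_S$ is quasi-finite. By Zariski's main theorem, $U$ is open in a finite $\A^n_S$-scheme $\overline U$. The subsets $Z$ and $\overline U\setminus U$ are closed and disjoint, so some $e\in\cO(\overline U)$ equals $1$ on the first and vanishes on the second. A power of $e^2-e$ then lies in the ideal $(\varphi_1,\dots,\varphi_n)$.

For $\delta\in K^\times$, the locus $|\varphi_1|,\dots,|\varphi_n|\leqslant|\delta|$ in $\overline U^{\mathrm{an}}$ is an affinoid. It is finite over $\Sp R\times\mathbb B^n$ through the functions $T_i=\varphi_i/\delta$. For small $\delta$ we have $\|e^2-e\|<1$ on it, so it is the disjoint union of the rational domains $|e|\geqslant1$ and $|1-e|\geqslant1$. Let $D$ be the first of these. It is an affinoid open subset of $U^{\mathrm{an}}$, it contains $Z$, and it is finite over $\Sp R\times\mathbb B^n$.

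\emph{Second step.} Choose $\lambda\in K^\times$ with $\|\lambda x_i\|<1$ on $D$ for all $i$. For a power $q$ of $p$, put $w_i=T_i^q+\lambda x_i$. The morphisms $(w_i)$ and $(T_i^q)$ from $D$ to $\Sp R\times\mathbb B^n$ have the same reduction. A morphism of affinoids is finite if and only if its reduction is finite \cite[6.3.5, Theorem 1]{BGR}. Hence $w=(w_i)$ is finite.

Write $dT_i=\sum_jc_{ij}\,dx_j$ in the relative differentials of $D$. Then
\[
dw_i=\lambda\Bigl(dx_i+q\lambda^{-1}T_i^{q-1}\sum_jc_{ij}\,dx_j\Bigr).
\]
Take $q$ so large that $\|q\lambda^{-1}c_{ij}\|<1$ for all $i,j$. The $dw_i$ are then a basis, so $w$ is finite étale. It is surjective, because $\mathbb B^n$ is geometrically connected and $D\supset Z$ meets every fibre over $\Sp R$. The preimage of the zero section is $\Sp R'$ for a finite étale cover $R'$ of $R$. The homomorphism $\cO(U)\to\cO(D)\to R'$ gives the required section.
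\end{proof}

\section{Homogeneous spaces, torsors and vector bundles}

\subsection{The question for torsors}

The next corollary makes no assumption on the type of the group. Its last assertion was proved for finite syntomic covers, over any ring, in \cite[\S6]{GLL}.

\begin{corollary}\label{torsors}
Let $S$ be an affine $\F_p$-scheme, or the spectrum of a ring as in Theorem \ref{padic}. Let $G$ be a reductive $S$-group scheme and let $E$ be a $G$-torsor.
\begin{enumerate}
\item[\textup{(i)}] Over some finite étale cover of $S$, the group $G$ has a Borel subgroup $B$ containing a maximal torus $T$, and $E$ is induced from a $T$-torsor.
\item[\textup{(ii)}] If $G$ is split, or if $S$ is noetherian and normal, then $E$ is Zariski-locally trivial on some finite étale cover.
\item[\textup{(iii)}] Every vector bundle on $S$ is a direct sum of line bundles on some finite étale cover.
\end{enumerate}
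\end{corollary}

\begin{proof}
The scheme of Borel subgroups of a reductive group scheme is smooth, projective and surjective over the base \cite[XXII, 5.8.3]{SGA3}. By Theorem \ref{main} or \ref{padic}, we may therefore assume that $G$ has a Borel subgroup $B$. The quotient $E/B$ is the scheme of Borel subgroups of the twist of $G$ by $E$, so we may also assume that $E$ reduces to $B$. Over an affine base, $B$ contains a maximal torus $T$, and $H^1(S,T)\to H^1(S,B)$ is bijective \cite[XXVI, 2.3]{SGA3}. This proves (i).

If $G$ is split, we can take $T$ split. If $S$ is noetherian and normal, then $T$ splits over a finite étale cover \cite[X, 5.16]{SGA3}. Torsors under split tori are Zariski-locally trivial, which proves (ii). Taking $G=\mathrm{GL}_r$ and the diagonal torus gives (iii).
\end{proof}

\subsection{The question for abelian varieties}

\begin{theorem}\label{abelian}
Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field $k$ of characteristic $p$.
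\begin{enumerate}
\item[\textup{(i)}] Let $\Theta$ be an effective ample divisor and let $Y\to A\setminus\Theta$ be smooth, projective and surjective. There are a normal variety $B$ and a finite surjection $\pi\colon B\to A$, étale outside $\Theta$, such that $Y$ has a section over $\pi^{-1}(A\setminus\Theta)$.
\item[\textup{(ii)}] If the $p$-rank of $A$ is at most $g-2$, then some Severi--Brauer scheme over $A$ has no rational section over any connected finite étale cover of $A$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Apply Theorem \ref{main} to the affine variety $A\setminus\Theta$, and normalize $A$ in a connected component of the resulting cover.

(ii) \emph{First step: $\Br(A)[p]$ is infinite.} By \cite{Yan} (see also \cite{GSY}), $\Br(A)$ contains the $k$-points of a connected commutative unipotent group of dimension
\[
\binom g2-\sum_\mu\max(0,1-\mu),
\]
where $\mu$ runs over the slopes of $H^2_{\mathrm{cris}}(A)=\Lambda^2H^1_{\mathrm{cris}}(A)$, with multiplicities. Write the slopes of $H^1_{\mathrm{cris}}(A)$ as $\lambda_i$ and $1-\lambda_i$, with $\lambda_1\leqslant\dots\leqslant\lambda_g\leqslant\frac12$. A pair $i<j$ contributes $(1-\lambda_i-\lambda_j)+(\lambda_j-\lambda_i)$ to the sum. The dimension is therefore $2\sum_{i<j}\lambda_i$. It is positive, because the hypothesis says that $\lambda_{g-1}>0$.

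\emph{Second step: étale covers kill only finitely many of these classes.} A connected finite étale cover $B\to A$ is a separable isogeny, whose Galois group $\Gamma\subset B(k)$ acts by translations \cite[\S18]{Mum}. Let $N_B$ be the kernel of $\Br(A)\to\Br(B)$. The Hochschild--Serre spectral sequence gives an exact sequence
\[
H^2(\Gamma,k^\times)\longrightarrow N_B\longrightarrow H^1(\Gamma,\Pic B).
\]
The first group is killed by an integer prime to $p$, since $k^\times$ is uniquely $p$-divisible. The group $\Gamma$ acts trivially on $\Pic^0B$ and on the torsion-free group $\mathrm{NS}(B)$. So the last group is a quotient of $\mathrm{Hom}(\Gamma,\Pic^0B)$, a finite group whose $p$-primary part is generated by $g^2$ elements. Hence $N_B[p]$ has order at most $p^{g^2}$. Any two covers are dominated by a third, so the union of the groups $N_B[p]$ satisfies the same bound.

Choose $\alpha\in\Br(A)[p]$ outside this union. It is the class of a Severi--Brauer scheme \cite[Theorem 4.2.1]{CTS}. A rational section over $B$ would kill $\alpha$ in $\Br(k(B))$, and hence in $\Br(B)$, since $B$ is regular.
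\end{proof}

\subsection{Some applications}

The following is an affine counterpart of the theorem of Lange and Stuhler \cite{LS} on bundles trivialized by finite étale covers of projective varieties.

\begin{theorem}\label{bundles}
Let $R$ be an $\F_p$-algebra and let $V$ be a finitely generated projective $R$-module of rank $r$. Then $V$ becomes free over a finite étale cover of $R$ if and only if $v=[V]-r$ is torsion in $K_0(R)$.
\end{theorem}

\begin{proof}
Suppose that $V$ becomes free over a finite étale cover $R'$. Decomposing $\Spec R$, we may assume that $R'$ has constant rank $d\geqslant1$. The projection formula gives $v\cdot[R']=0$. The class $[R']-d$ has rank $0$, so it is nilpotent. Hence a power of $d$ kills $v$.

Conversely, suppose that $v$ is torsion. We are free to replace $R$ by a finite étale cover. Let $F$ denote the absolute Frobenius.

\emph{First step.} By Corollary \ref{torsors} we may assume that $V=L_1\oplus\dots\oplus L_r$, with $L_i$ of rank $1$. Each $[L_i]-1$ is nilpotent, so the subring of $K_0(R)$ generated by the $[L_i]$ is a finitely generated abelian group. It is stable under $F^*$, and its torsion subgroup is finite. Thus $F^{a*}v=F^{(a+b)*}v$ for some $a\geqslant0$ and $b\geqslant1$.

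For large $c$, the module $W=F^{a*}V\oplus R^c$ then admits an isomorphism $F^{b*}W\cong W$. The bases of $W$ fixed by this isomorphism form a finite étale cover of $R$, which is locally a pullback of the Lang map of $\mathrm{GL}_{r+c}$. We may therefore assume that $F^{a*}V$ is stably free.

\emph{Second step.} Suslin \cite{Sus} proved that, over any commutative ring, a unimodular row of the form $(a_0,a_1,a_2^2,\dots,a_m^m)$ is the first row of an invertible matrix. Over $\overline R$, every unimodular row has this form, so stably free $\overline R$-modules are free. In particular $F^{a*}V$ becomes free over $\overline R$. The Frobenius of $\overline R$ is surjective and its kernel is a nil ideal, so $V\otimes_R\overline R$ is itself free.

The scheme of bases of $V$ thus has a section over a finite syntomic cover of $R$. It is smooth and affine over $R$, so Theorem \ref{criterion} applies.
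\end{proof}

\begin{theorem}\label{uniform}
Let $k$ be a field of characteristic $p$ and let $X$ be a smooth connected affine $k$-variety of dimension $n$. The following are equivalent:
\begin{enumerate}
\item[\textup{(i)}] some finite étale cover of $X$ is also a finite étale cover of $\A^n_k$;
\item[\textup{(ii)}] the class $[\Omega_{X/k}]-n$ is torsion in $K_0(X)$;
\item[\textup{(iii)}] the class $c_i(\Omega_{X/k})$ is torsion in $\CH^i(X)$ for every $i\geqslant1$.
\end{enumerate}
\end{theorem}

\begin{proof}
The Chern character is an isomorphism $K_0(X)_{\mathbb Q}\cong\CH^*(X)_{\mathbb Q}$ \cite[\S15.2]{Ful}, so (ii) and (iii) are equivalent. A cover as in (i) trivializes $\Omega_{X/k}$, so (i) implies (ii) by Theorem \ref{bundles}.

Assume (ii). By Theorem \ref{bundles} we may assume that $\Omega_{X/k}$ is free. Let $t_1,\dots,t_N$ generate the $k$-algebra $\cO(X)$, and write a basis of $\Omega_{X/k}$ as $\sum_jb_{ij}\,dt_j$, for $i=1,\dots,n$. Let $a_{ij}$ be the coordinates on $\A^{nN}_X$. Let $Y\subset\A^{nN}_X$ be the open subset where the $n$ sections $\sum_ja_{ij}^p\,dt_j$ form a basis of the pullback of $\Omega_{X/k}$.

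The equations $a_{ij}^p=b_{ij}$ define a finite syntomic cover of $X$ contained in $Y$. By Theorem \ref{criterion}, $Y$ has a section over a finite étale cover $X'\to X$. We regard the $a_{ij}$ as functions on $X'$ through this section, and put
\[
y_i=\sum_ja_{ij}^p\,t_j .
\]
The forms $dy_i=\sum_ja_{ij}^p\,dt_j$ are a basis of $\Omega_{X'/k}$.

Choose a Noether normalization $(\psi_1,\dots,\psi_n)\colon X'\to\A^n_k$. By Lemma \ref{nagata}, for a large power $q$ of $p$, the functions $\psi_i^q+y_i$ define a finite morphism $X'\to\A^n_k$. Their differentials are the $dy_i$, so this morphism is étale. It is surjective because $\A^n_k$ is connected.
\end{proof}

\begin{corollary}
In characteristic $p$, every non-empty affine open subset of an abelian variety of dimension $g$ has a finite étale cover in common with $\A^g$.
\end{corollary}

\begin{proof}
Its cotangent bundle is trivial.
\end{proof}

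\begin{remark}\label{kpi1}
Achinger's theorem \cite{Ach} says that, on an affine $\F_p$-scheme $S=\Spec R$, every étale cohomology class $\alpha$ of positive degree with finite locally constant coefficients dies on a finite étale cover. His proof uses higher ramification theory. Here is how the statement follows from Theorem \ref{criterion}.

We may assume that the coefficients are constant. Then $\alpha$ dies over $\overline R$ \cite[Étale Cohomology, ``Absolutely integrally closed vanishing'']{Stacks}, and so on a finite syntomic cover $Z\subset\A^n_S$. By Gabber's theorem \cite{Gab}, the henselization of $\A^n_S$ along $Z$ has the same cohomology as $Z$. Hence $\alpha$ dies on an affine étale neighbourhood $Y$ of $Z$. The scheme $Y$ is smooth over $S$ and has a section over $Z$, so it has one over a finite étale cover, and $\alpha$ dies on that cover.
\end{remark}

\end{document}
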